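\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\tm}{\tilde m}
\newcommand{\tN}{\tilde N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Asymmetric waves with constant vorticity]
{Asymmetric periodic water waves with constant vorticity:
the sharp range of surface tension}
\author{Claude}
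\date{Autonomous unpublished manuscript}

\begin{abstract}
Wang, Yan and Zhou recently constructed periodic water waves in finite
depth that have no axis of symmetry, by placing three concentrated
vortices in each period. We show that such vortices are not needed.
Irrotational asymmetric waves of arbitrarily small amplitude, and of
every sufficiently large minimal period, exist for every Bond number in
$(0,1/3]$. For larger Bond numbers all periodic waves close to a uniform
flow are symmetric. We find the corresponding sharp threshold for every
prescribed constant vorticity. In particular, constant vorticity supports
asymmetric waves without stagnation points for every positive surface
tension. With affine vorticity we obtain asymmetric waves for every
surface tension, including zero, and every period.
\end{abstract}
\keywords{Water waves, asymmetric traveling waves, constant vorticity}
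\subjclass[2020]{Primary 76B15; Secondary 35R35, 76B45}
\maketitle

\section{Introduction}

Almost all periodic water waves that have been constructed rigorously are
even about a crest, although computations \cite{Zufiria,GWV} have long
indicated that asymmetric ones exist. Wang, Yan and Zhou \cite{WYZ}
proved the existence of asymmetric periodic waves in finite depth for
every value of the surface tension. In their waves the asymmetry comes
from inside the fluid: each period contains three small vortex cores at
unequal distances, each with its own nonlinear vorticity function.

One would like to know whether the free surface can break the symmetry by
itself, in an irrotational flow or over a linear shear current. In this
paper we determine the exact range of surface tension for which this
happens at small amplitude.

\subsection*{Formulation of the water-wave problem}

Fix the gravity $g>0$, the depth $h>0$ and the surface tension
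$\sigma\ge0$. The fluid occupies $\Omega_\eta=\{0<y<h+\eta(x)\}$ and has
velocity $(\psi_y,-\psi_x)$ in the moving frame. A \emph{wave} is a
classical solution of
\begin{equation}\label{ww}
\begin{cases}
\Delta\psi=\gamma-a\psi&\text{in }\Omega_\eta,\\
\psi=\text{const}&\text{on }y=0,\\
\psi=0,\quad \frac12|\nabla\psi|^2+g\eta+\sigma\varkappa=\text{const}
&\text{on }y=h+\eta(x),
\end{cases}
\end{equation}
where $\varkappa=-\eta''(1+\eta'^2)^{-3/2}$ and $a,\gamma$ are constants.
With the pressure given by Bernoulli's law, it solves the steady Euler
problem of \cite{WYZ}, where $h=\pi$ and $\sigma=\alpha^2$. The vorticity
is \emph{affine} in general, \emph{constant} if $a=0$, and zero if
$a=\gamma=0$.

As in \cite{CV,WYZ}, depth means conformal mean depth. Thus an
$L$-periodic wave has depth $h$ if there is a conformal map $z$ from
$\R\times(0,h)$ onto $\Omega_\eta$, taking bottom to bottom, such that
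$z(\zeta)-\zeta$ is $L$-periodic. (See Remark~\ref{rem} for the ordinary
mean depth.) A wave is \emph{asymmetric} if $\eta(x_0+\cdot)$ is not even
for any $x_0$, and \emph{symmetric} otherwise. For $a=0$ the laminar
flows of depth $h$ are
\[
\Psi_c(y)=c(y-h)+\tfrac\gamma2(y-h)^2,\qquad c\in\R,
\]
and the \emph{distance} from a wave to $\Psi_c$ is
$\|\eta\|_{C^3(\R)}+\sup_{\Omega_\eta}|\nabla(\psi-\Psi_c)|$.

\subsection*{Background and related work}

Symmetry follows from monotonicity assumptions on the profile; see
\cite{CEW}. Kozlov and Lokharu \cite{KL} found asymmetric gravity waves
with critical layers, which are not known to be periodic. M{\ae}hlen and
Svensson Seth \cite{MS} found asymmetric periodic waves for the
capillary-gravity Whitham equation, and Svensson Seth \cite{Seth}
identified the mechanism: two Fourier modes resonate and their coupling
coefficient vanishes. These two conditions select special values of the
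surface tension. A computer-assisted study of this mechanism for the
Euler equations, by Buffoni, Dahne, Ehrnstr\"om and Svensson Seth, is
announced in \cite{WYZ}. Resonant bifurcation with constant or affine
vorticity is studied in \cite{BBMM,EEW,AV}.

The work closest to our first theorem concerns multi-pulse solitary
waves. Buffoni, Groves and Toland \cite{BGT} found a horseshoe in the
irrotational problem in a parameter region near Bond number $1/3$ and
Froude number $1$. Asymmetric periodic orbits are implicit in that
result. For Bond numbers below $1/3$, Iooss and Kirchg\"assner \cite{IK}
constructed solitary wave packets, and Buffoni and Groves \cite{BG}
obtained infinitely many solitary waves by a variational argument. Groves
and Wahl\'en \cite{GW} constructed wave packets with constant vorticity.

\subsection*{Main results}

Set
\[
c_*=\tfrac12|\gamma|h+\sqrt{gh+\tfrac14\gamma^2h^2},\qquad
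\sigma_*=\tfrac13hc_*^2 .
\]

\begin{theorem}\label{th1}
Let $g,h>0$ and $\gamma\in\R$. Consider waves of depth $h$ and constant
vorticity $\gamma$.
\begin{enumerate}
\item[(i)] If $0<\sigma\le\sigma_*$, there is $c_0\ne0$ with the
following property. For every $r>0$ there is $L_0$ such that, for every
$L\ge L_0$, there exists a smooth asymmetric wave of minimal period $L$
at distance less than $r$ from $\Psi_{c_0}$.
\item[(ii)] If $\sigma>\sigma_*$ and $c_0\in\R$, or if $\sigma=0$ and
$c_0\ne0$, there is $r>0$ such that every periodic wave at distance less
than $r$ from $\Psi_{c_0}$ is symmetric, whatever its period.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Irrotational asymmetric periodic waves of arbitrarily small amplitude
exist whenever $0<\sigma/(gh^2)\le1/3$. For every $\sigma>0$ there are
asymmetric periodic waves of depth $h$ with constant vorticity and
without stagnation points.
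\end{corollary}

Our second theorem covers pure gravity waves and short periods. It
contains \cite[Theorems~1.1 and~2.1]{WYZ}, with an affine vorticity
function in place of the vortex cores.

\begin{theorem}\label{th2}
Let $g,h,L>0$ and $\sigma\ge0$. Put $j=2$ if $\sigma>0$ and $j=3$ if
$\sigma=0$. There is $k\in\frac{2\pi}L\mathbb N$ such that, for all
sufficiently small $z_1,z_j\in\C$ with $\im(\bar z_1^{\,j}z_j)\ne0$,
problem \eqref{ww} has for suitable $a,\gamma$ an asymmetric solution of
depth $h$ and period $2\pi/k$ with
\[
\eta=2\re\bigl(z_1e^{ikx}+z_je^{ijkx}\bigr)+O(|z_1|^2+|z_j|^2)
\quad\text{in }C^2 .
\]
\end{theorem}

If $|z_j|/|z_1|$ is small, these waves have a single crest in each
minimal period. Theorem~\ref{th1}(ii) concerns small waves only. We do
not decide whether asymmetric waves of large amplitude with the
prescribed vorticity $\gamma$ exist for all $\sigma>\sigma_*$, or for
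$\sigma=0$.

To prove Theorem~\ref{th1}(i) we glue three solitary waves in each
period, at three different distances. Gluing near a saddle-focus is a
classical idea \cite{Devaney,Lin}, but it requires a nondegenerate
solitary wave. The envelope equation of a wave packet has a phase
invariance, which formal asymptotics show to be broken only by
exponentially small terms \cite{YA}. We do not compute these terms.
Instead we continue the packets analytically in the depth to a limit
governed by the Kawahara equation, where a positivity argument gives
nondegeneracy. This leaves a discrete set of possibly degenerate depths,
and $h$ may belong to it. However, the solitary waves carry nonzero mass.
The depth $d$ of the background flow must therefore differ from $h$ by an
amount of order $1/L$. The linearized inverse then loses at most a power
of $L$, while the gluing errors are exponentially small.

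Section~2 sets up the equation and states the properties of the solitary
waves that we need. Sections~3 and~4 prove them. Sections~5 and~6 carry
out the reduction and solve the reduced equations. Section~7 proves
Theorem~\ref{th1}(ii), Section~8 proves Theorem~\ref{th2}, and Appendix~A
determines the signs of two coefficients.

\section{Outline of the construction}

In Sections~2--7 we take $a=0$. Replacing $\psi$ by $-\psi$, we may
assume $\gamma\ge0$. We write $D=-i\partial_s$,
$\hat u(\xi)=\int ue^{-i\xi s}ds$, and $\langle\cdot,\cdot\rangle$ for
the inner product of $L^2(\R)$.

\subsection{The equation for the free surface}

We use conformal variables as in \cite{CV,Martin}. Fix $d>0$ and
$c\in\R$, and let $K=D\coth(dD)$. Given a small function $v(s)$, let $z$
be holomorphic in $\R\times(0,d)$, with bounded imaginary part equal to
$0$ on the bottom and to $d+v$ on the top. On the top, $z'=1+Kv+iv'$.
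Hence $\re z'>0$, and $z$ maps the strip conformally onto the region
below a graph. Put
\[
\psi=c(y-d)+\tfrac\gamma2(y-d)^2-\chi,
\]
where $\chi\circ z$ is bounded and harmonic with boundary values $0$ and
$cv+\frac\gamma2v^2$. Then $\Delta\psi=\gamma$, $\psi$ is constant on the
bottom, and $\psi=0$ on the surface. There the quantity
$\frac12(|\nabla\psi|^2-c^2)+g(y-d)+\sigma\varkappa$ equals
\begin{equation}\label{B}
\B(v)=\frac{\bigl(c+\gamma(v+vKv-\frac12K(v^2))\bigr)^2}{2|z'|^2}
-\frac{c^2}2+gv+\sigma\frac{v'Kv'-(1+Kv)v''}{|z'|^3}.
\end{equation}
So a solution of $\B(v)=0$ with period $\Lambda$ and mean $\bar v$ gives
a wave. Since $Kv$ has mean $\bar v/d$, a dilation of the strip shows
that this wave has
\begin{equation}\label{depth}
\text{depth }d+\bar v\quad\text{and period }\Lambda(d+\bar v)/d .
\end{equation}

For every small $v$, periodic or in $H^2(\R)$, we have
\begin{equation}\label{id}
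\int\B(v)v'\,ds=0,
\end{equation}
the integral being over a period or over $\R$. Indeed, if
$\theta=\arg z'$, then $\varkappa v'=(\cos\theta)'$. The integral of
$|\nabla\psi|^2v'$ vanishes by the divergence theorem for the
divergence-free field
$(\frac12(\psi_x^2-\psi_y^2)-\gamma\psi,\ \psi_x\psi_y)$.

We write $\B(v)=m(D)v-N(v)$, where $N$ is at least quadratic and
\[
m(\xi)=g+\gamma c+\sigma\xi^2-c^2d^{-1}f(d\xi),
\]
\begin{equation}\label{ML}
f(\xi)=\xi\coth\xi=1+2\sum_{n\ge1}\frac{\xi^2}{\xi^2+n^2\pi^2}.
\end{equation}
In particular, $f$ is increasing and strictly concave as a function of
$\xi^2$.

\subsection{Local estimates}

Let $d$ be close to $h$, and fix $b>0$ with $2b<\pi/h$. For $j\in\Z$ put
\[
|u|_p(j)=\|u\|_{H^p(j,j+1)},\qquad
[u](j)=\sum_le^{-b|j-l|}|u|_2(l),\qquad \|u\|_*=\sup_j|u|_2(j).
\]
For $\rho>0$, let $H^p_\rho$ be the space with norm
$\|u\|_{p,\rho}=(\sum_je^{2\rho|j|}|u|_p(j)^2)^{1/2}$.

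\begin{lemma}\label{loc}
\begin{enumerate}
\item[(a)] If $\mathsf m$ is holomorphic on $|\im\xi|\le b'$ and
$|\mathsf m(\xi)|\le C(1+|\xi|)^{p-q}$ there, with integers $p,q\ge0$,
then $|\mathsf m(D)u|_q(j)\le C\sum_le^{-b'|j-l|}|u|_p(l)$.
\item[(b)] For small $\|v\|_*$ we have $N(v)=\sum_{n\ge2}N_n(v,\dots,v)$,
with $N_n$ symmetric, $n$-linear, and
\begin{equation}\label{mult}
|N_n(u_1,\dots,u_n)|_0\le C^n[u_1]\cdots[u_n]\quad\text{on }\Z .
\end{equation}
If $\sigma=0$, this holds with $|\cdot|_1$ on the left.
\item[(c)] If $\sigma>0$, $\B(v)=0$ and $\|v\|_*$ is small, then $v$ is
smooth and $\|v\|_{C^p}\le C_p\|v\|_*$ for every $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split $u$ by a partition of unity, conjugate with $e^{\pm b's}$
and use Plancherel's theorem. By (a), $|Ku|_1\le C[u]$ and
$|K(u_1u_2)|_1\le C[u_1][u_2]$. Now (b) follows because $H^1(j,j+1)$ is
an algebra, and $\B$ is analytic in $v,v',Kv,K(v^2)$ and affine in
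$v'',Kv'$. For (c), the equation gives $\theta'=-\varkappa|z'|$ the same
local regularity as $z'$, and $(\log|z'|)'=K\theta$. So $z'$ gains a
derivative, and we iterate.
\end{proof}

In particular,
\begin{equation}\label{L2}
\|N_n\|_{L^2}\le C^n\|u_1\|_{H^2}\prod_{l\ge2}\|u_l\|_*,\qquad
\|N_n\|_{L^1}\le C^n\|u_1\|_{H^2}\|u_2\|_{H^2}\prod_{l\ge3}\|u_l\|_* .
\end{equation}

\subsection{Approximate solutions}

The approximate solutions will be sums of translates of the following
solitary waves.

\begin{proposition}\label{key}
Let $0<\sigma\le\sigma_*$. There are $c_0>0$ and $b_0\in(0,b)$ with the
following property. For every small $r>0$ there are a neighbourhood $J$
of $h$, an analytic function $c=c(d)$ on $J$, and even solutions $V=V_d$
of $\B(V)=0$, with $|c-c_0|+\|V\|_*<r$, such that:
\begin{enumerate}
\item[(a)] The zeros of $m$ in $|\im\xi|\le b_0$ are simple and equal to
$\pm k\pm i\lambda$, where $k,\lambda>0$ are analytic in $d$ and
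$2\lambda<b_0$.
\item[(b)] With $\rho=\frac34\lambda(h)$, the map
$d\mapsto V_d\in H^2_\rho$ is continuous.
\item[(c)] The function $F=N(V)\in H^0_{2\rho}$ satisfies
$\hat F(k+i\lambda)\ne0$.
\item[(d)] $\mathcal M:=\int V_h\,ds\ne0$.
\item[(e)] There are $C$ and $n_0$ such that, for $d\in J\setminus\{h\}$
and $\phi\in H^0_\rho$, the problem
\[
\B'(V)w=\phi+\mu V',\qquad\langle w,V'\rangle=0
\]
has a unique solution $(w,\mu)\in H^2_\rho\times\R$, and
$\|w\|_{2,\rho}+|\mu|\le C|d-h|^{-n_0}\|\phi\|_{0,\rho}$.
\end{enumerate}
\end{proposition}

\section{The solitary waves}

\subsection{Scaling}

For $c>0$ put
\[
G=\frac{(g+\gamma c)d}{c^2},\qquad\beta=\frac\sigma{dc^2},\qquad
\omega=\frac{\gamma d}c\in[0,G].
\]
The substitution $v(s)=-d\delta^4u(\delta s/d)$, followed by division by
$-c^2\delta^8$, turns $\B(v)=0$ into
\begin{equation}\label{sc}
\tm(D)u=\tN(u),\qquad
\tm(\xi)=\delta^{-4}\bigl(G+\beta\delta^2\xi^2-f(\delta\xi)\bigr).
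\end{equation}
Here $v/d$, $Kv$ and $v'$ become $-\delta^4u$, $-\delta^4f(\delta D)u$
and $-\delta^5u'$. For bounded $\delta$ we have
$|f(\delta\xi)-1|\le C\delta(1+|\xi|)$ in a fixed strip. Hence $\tN_n$
satisfies \eqref{mult} and \eqref{L2} with the constant
$C^n\delta^{4(n-2)}$, and $\tN_2$ is continuous up to $\delta=0$ in the
corresponding operator norms. At $\delta=0$, \eqref{B} gives
\begin{equation}\label{N0}
\tN(u)=\Theta u^2,\qquad\Theta=\tfrac12(3-3\omega+\omega^2)>0 .
\end{equation}

\subsection{Wave packets}

Assume in this subsection that $0<\sigma<\sigma_*$. For $\delta,\ep\ge0$
choose
\[
\beta=\frac{f'(\delta)}{2\delta},\qquad
G=f(\delta)-\tfrac12\delta f'(\delta)+\delta^4\ep^2 .
\]
Then $\beta>0$ and $G\ge1$. By \eqref{ML}, $\tm=M_\delta+\ep^2$, where
\begin{equation}\label{M}
M_\delta(\xi)=(\xi^2-1)^2\sum_{n\ge1}
\frac{2n^2\pi^2}{(n^2\pi^2+\delta^2)^2(n^2\pi^2+\delta^2\xi^2)} .
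\end{equation}
Thus $M_0=(\xi^2-1)^2/45$. For $\delta$ bounded,
$M_\delta\ge C^{-1}(\xi^2-1)^2/(1+\delta^2\xi^2)$. It follows that, for
fixed $\ep>0$, the operator $\tm(D)^{-1}:L^2\to H^2$ is norm-continuous
in $\delta$ up to $\delta=0$.

The constants $g,\sigma,\gamma$ remain fixed. The speed $c$ is the unique
positive root of $\beta Gc^4=\sigma(g+\gamma c)$, and
$d=\sigma/(\beta c^2)$. Both are analytic in $(\delta,\ep)$.

Let $\ep=0$. At $\delta=0$, $d$ is the depth for which $\sigma_*=\sigma$,
so $d<h$. As $\delta\to\infty$ we have $\beta G\to\frac14$ and
$\beta\to0$, so $d\to\infty$. Moreover $\partial_\delta d\ne0$ for
$\delta>0$. Indeed, at $\xi=\delta/d$ we have $m=\partial_\xi m=0$,
$\partial_cm<0$ and $\partial_\xi^2m>0$. If $\partial_\delta d=0$,
differentiating the two equations would give
$\partial_\delta c=\partial_\delta(\delta/d)=0$, which is absurd.

Hence $d(\delta_0,0)=h$ for a unique $\delta_0>0$. We set
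$c_0=c(\delta_0,0)$. For small $\ep$ we can use $d$ instead of $\delta$
as an analytic parameter near $\delta_0$.

For $\ep=0$, let $\kappa=\frac12M_\delta''(1)>0$, and let $\nu$ be the
coefficient of $\cos s$ in
\[
2\tN_2\bigl(\cos,M_\delta(D)^{-1}\tN_2(\cos,\cos)\bigr)
+\tN_3(\cos,\cos,\cos).
\]
Appendix~A shows that $\nu$ and the mean of $\tN_2(\cos,\cos)$ are
positive for all $\delta\ge0$. Put
$Q(X)=\sqrt{2/\nu}\,\sech(X/\sqrt\kappa)$. The next result is proved by
the Fourier reduction used in \cite{Groves}; what we need in addition is
uniformity down to $\delta=0$.

\begin{proposition}\label{packet}
For small $\ep>0$ and $0\le\delta\le\delta_0+1$, equation \eqref{sc} has
an even solution $u=u_1+u_2$ with
\[
u_1=\ep\re\bigl(A(\ep s)e^{is}\bigr),\qquad
\|u_2\|_{H^2}\le C\ep^{3/2},\qquad \|A-Q\|_{H^1}\to0\ \ (\ep\to0),
\]
uniformly in $\delta$. Here $u_1=\Pi u$, and $\Pi$ is the Fourier
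projection onto $||\xi|-1|\le\frac1{10}$. The solution is continuous in
$\delta$ and analytic for $\delta>0$, with values in $H^2$. The operator
$\mathcal T=I-\tm(D)^{-1}\tN'(u)$ on $H^2$ is Fredholm of index zero, and
$\int\tN(u)\,ds>0$.
\end{proposition}

\begin{proof}
Let $A$ lie in a fixed ball of $H^1(\R;\C)$. Define $u_1$ as above, after
discarding the frequencies of $A$ larger than $1/(10\ep)$. Then
$\|u_1\|_{H^2}\le C\ep^{1/2}$ and $\|u_1\|_*\le C\ep$. By \eqref{M},
$(1-\Pi)\tm(D)^{-1}:L^2\to H^2$ is uniformly bounded. So \eqref{L2} and
the contraction principle give a solution of
\[
u_2=(1-\Pi)\tm(D)^{-1}\tN(u_1+u_2),\qquad\|u_2\|_{H^2}\le C\ep^{3/2}.
\]
Since $\Pi\tN_2(u_1,u_1)=0$, we obtain
$u_2=\tm(D)^{-1}\tN_2(u_1,u_1)+O(\ep^{5/2})$ in $H^2$. Therefore, in
$L^2$,
\begin{align*}
\Pi\tN(u_1+u_2)
&=\Pi\Bigl(2\tN_2\bigl(u_1,\tm(D)^{-1}\tN_2(u_1,u_1)\bigr)
+\tN_3(u_1,u_1,u_1)\Bigr)+O(\ep^3)\\
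&=\ep^3\nu\,\Pi\re\bigl((|A|^2A)(\ep s)e^{is}\bigr)+O(\ep^3).
\end{align*}
In the second line we replaced the Lipschitz symbol of the trilinear
expression by its values at the frequencies $\pm1$. By Young's inequality
this costs $O(\ep^{7/2})$. The main term has $L^2$ norm of order
$\ep^{5/2}$.

The multiplier $\ep^2/\tm(1+\ep\xi)$, restricted to $|\xi|\le1/(10\ep)$,
converges to $(1+\kappa\xi^2)^{-1}$ in norm from $L^2$ to $H^1$. So the
remaining equation $u_1=\Pi\tm(D)^{-1}\tN(u_1+u_2)$ reads $A=T_\ep(A)$,
where
\[
T_\ep(A)\to T_0(A)=\nu(1-\kappa\partial_X^2)^{-1}(|A|^2A)
\quad\text{in }H^1,
\]
uniformly in $A$ and $\delta$. The same estimates give the convergence of
the derivatives with respect to $A$.

Now $T_0(Q)=Q$, the operator $T_0'(Q)$ is compact, and the kernel of
$I-T_0'(Q)$ is spanned by $iQ$ and $Q'$. Even functions $u$ correspond to
real $\hat A$, and on this subspace $I-T_0'(Q)$ is invertible. The
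contraction principle yields a fixed point $A\to Q$, continuous in
$\delta$. The operator $I-T_\ep'(A)$ is Fredholm of index zero and is
invertible on the subspace. Eliminating $u_2$ transfers both properties
to $\mathcal T$. Analyticity in $\delta$ follows from the analytic
implicit function theorem in the even class.

Finally, by \eqref{L2},
$\int\tN(u)=\int\tN_2(u_1,u_1)+O(\ep^2)$. The last integral is
$\ep(\int Q^2+o(1))$ times the mean of $\tN_2(\cos,\cos)$.
\end{proof}

\section{The linear problems}

\subsection{The Kawahara equation}

Positivity of the Fourier transform was used to obtain spectral
information in \cite{Albert}, and the rearrangement
$\hat u\mapsto|\hat u|$ is taken from \cite{LS}.

\begin{lemma}\label{kaw}
Let $p(\xi)=p_4\xi^4+p_2\xi^2+p_0$ be positive on $\R$, with $p_4>0$.
Then $p(D)u=u^2$ has a nonzero real solution $u\in H^2$ with
$\hat u\ge0$. For every such solution, the kernel of $p(D)-2u$ is spanned
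by $u'$.
\end{lemma}

\begin{proof}
Maximize $\int w^3$ subject to $\|w\|^2:=\langle p(D)w,w\rangle=1$.
Replacing $\hat w$ by $|\hat w|$, we may take a maximizing sequence with
$\hat w_n\ge0$. Then $w_n(0)=\|w_n\|_\infty$ is bounded below, so a
subsequence has a weak limit $w\ne0$ with $\hat w\ge0$. The Brezis--Lieb
splitting gives $1\le\|w\|^3+(1-\|w\|^2)^{3/2}$. Hence $\|w\|=1$, and a
positive multiple of $w$ solves the equation.

Let $u$ be any solution as in the statement. It is smooth and even, and
$u''(0)<0$. Since $2\pi p\hat u=\hat u*\hat u$, the set $\{\hat u>0\}$
contains a neighbourhood of $0$ and is closed under addition. So
$\hat u>0$ everywhere. Put
\[
\mathcal Q(w)=\int p_4w''^2+p_2w'^2+(p_0-2u)w^2 .
\]
If $w\in H^2$ is real and odd, write $\hat w=i\vartheta\hat u$ with
$\vartheta$ real and odd. With $\xi_3=-\xi_1-\xi_2$, the equation for
$\hat u$ gives
\[
\mathcal Q(w)=\frac1{12\pi^2}\iint
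\bigl(\vartheta(\xi_1)+\vartheta(\xi_2)+\vartheta(\xi_3)\bigr)^2
\hat u(\xi_1)\hat u(\xi_2)\hat u(\xi_3)\,d\xi_1d\xi_2 .
\]
Thus $\mathcal Q(w)\ge0$. Equality forces $\vartheta$ to be additive
almost everywhere, hence linear, so that $w\in\R u'$.

Suppose that the kernel contains an even $w\ne0$. Since
$\mathcal Q(u)=-\int u^3<0$, the span of $u$ and $w$ is two-dimensional,
and $\mathcal Q\le0$ on it. It contains $w_1\ne0$ with $w_1(0)=0$, and
$w_1'(0)=0$ by evenness. Then $w_2=\operatorname{sgn}(s)w_1$ is an odd
function in $H^2$ with $\mathcal Q(w_2)=\mathcal Q(w_1)\le0$. So $w_2$ is
a nonzero multiple of $u'$. This contradicts $w_2'(0)=0\ne u''(0)$.
\end{proof}

\begin{lemma}\label{pos}
For $\delta=0$ and small $\ep$, the solution in Proposition~\ref{packet}
satisfies $\hat u\ge0$.
\end{lemma}

\begin{proof}
Write $u=u^+-u^-$, where the transforms of $u^\pm$ are the positive and
negative parts of $\hat u$. Pair $\tm(D)u=\Theta u^2$ with $u^-$. A
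product of functions with nonnegative transforms has a nonnegative
integral, so
\[
E^2:=\langle\tm(D)u^-,u^-\rangle\le2\Theta\int u^+(u^-)^2 .
\]
Put $u_1^\pm=\Pi u^\pm$ and $u_2^\pm=(1-\Pi)u^\pm$. Then
$\|u_1^-\|_{L^2}\le E/\ep$ and $\|u_2^-\|_{L^2}\le CE$. Since
$\hat A\to\hat Q>0$ in $L^2$, the Cauchy--Schwarz inequality gives
\[
\|u_1^-\|_\infty\le C\ep^{-1/2}
\Bigl(\int_{\{\hat A<0\}}\frac{d\xi}{1+\xi^2}\Bigr)^{1/2}E
=o(\ep^{-1/2})E .
\]
Also $\|u^+\|_{H^2}\le C\ep^{1/2}$ and $\|u_2^+\|_{L^2}\le C\ep^{3/2}$.
The integral $\int u_1^+(u_1^-)^2$ vanishes by the frequency supports.
Each of $\int u_2^+(u_1^-)^2$, $\int u^+u_1^-u_2^-$ and
$\int u^+(u_2^-)^2$ is $o(1)E^2$. Hence $E=0$.
\end{proof}

For a solution $u$ of \eqref{sc}, define on $H^2\times\R$ the operator
\[
\mathcal A(w,\mu)=\bigl(\mathcal Tw-\mu\tm(D)^{-1}u',\
\langle w,u'\rangle\bigr).
\]
If $\delta=0$ and $\hat u\ge0$, then $\mathcal A$ is invertible. Indeed,
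it has index zero. If $\mathcal A(w,\mu)=0$, self-adjointness gives
$\mu=0$, and then Lemma~\ref{kaw}, applied to $\Theta u$, gives $w=0$.

\subsection{Proof of Proposition~\ref{key}}

\emph{Step 1: the case $\sigma<\sigma_*$.} Fix a small $\ep$. The
operators $\mathcal A$ are Fredholm of index zero, analytic in
$\delta\in(0,\delta_0+1)$, and norm-continuous at $\delta=0$. By
Lemma~\ref{pos} they are invertible for small $\delta$. By the analytic
Fredholm theorem, $\mathcal A^{-1}$ is meromorphic in $\delta$ on the
whole interval. In terms of the parameter $d$, this means that
\begin{equation}\label{pole}
\|\mathcal A^{-1}\|\le C|d-h|^{-n_0}\quad
\text{for $d\ne h$ close to $h$.}
\end{equation}
The corresponding $V_d$ has $\|V_d\|_*=O(\ep)$. The zeros of $\tm$ near
$\pm1$ are $\pm1\pm i\ep/\sqrt\kappa+O(\ep^2)$.

\emph{Step 2: the case $\sigma=\sigma_*$.} Let $c_0=c_*$ and $d=h$. For
small $\delta$, define $c<c_*$ by $G=1+\delta^4/45$. Then
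$c_*-c=O(\delta^4)$, so $0\le\beta-\frac13\le C\delta^4$. By \eqref{ML},
\[
\tm(\xi)=\frac1{45}+\frac{\beta-\frac13}{\delta^2}\,\xi^2
+\xi^4\sum_{n\ge1}\frac2{n^2\pi^2(n^2\pi^2+\delta^2\xi^2)} .
\]
As $\delta\to0$, $\tm(D)^{-1}\to45(1+D^4)^{-1}$ in norm from $L^2$ to
$H^2$. Lemma~\ref{kaw} gives a solution of the limit problem for which
$\mathcal T$ is invertible on even functions, $\mathcal A$ is invertible,
and $\int\tN(u)>0$. By the implicit function theorem, all of this
persists for a small $\delta>0$. With this $\delta$ and $c$ fixed, it
persists for $d$ near $h$. So \eqref{pole} holds with $n_0=0$, and
$\|V_d\|_*=O(\delta^4)$. The symbol $\tm$ has simple zeros near the roots
of $\xi^4=-1$.

In both cases the symbol $m$ for the parameters $(h,c_0)$ has real zeros
of total multiplicity four. Choose $b_0<b$ so that it has no other zeros
in $|\im\xi|\le b_0$. Rouch\'e's theorem gives (a), and also
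$|m(\xi)|\ge C^{-1}(1+|\xi|^2)$ on $\im\xi=b_0$, with $C$ independent of
$r$.

\emph{Step 3: weighted estimates.} Take $J$ compact and so small that
$|\lambda(d)/\lambda(h)-1|<\frac1{16}$, and put $\rho'=\frac78\lambda(h)$.
The map $d\mapsto V_d\in H^2$ is continuous. Given $\tau>0$, we can
therefore use one cutoff for all $d\in J$ to write $V=V^1+V^2$, with
$V^1$ compactly supported and $\|V^2\|_*\le\tau$. By \eqref{mult},
$|N(V)|_0\le C[V^1]+C\tau[V^2]$. Apply Lemma~\ref{loc}(a) to
$V=m(D)^{-1}N(V)$, and sum with the bounded weights
$\min(e^{\rho'|j|},R)$. For small $\tau$ the last term is absorbed.
Letting $R\to\infty$, we find that $V_d$ is bounded in $H^2_{\rho'}$.
Interpolation gives (b), and $F\in H^0_{2\rho}$ by \eqref{mult}.

Part (d) follows from $m(0)\int V=\int N(V)\ne0$. By \eqref{pole}, the
problem in (e) has a unique solution in $H^2\times\R$, with the
corresponding unweighted bound. The weighted bound follows from
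\[
w=m(D)^{-1}\bigl(\phi+\mu V'+N'(V)w\bigr),\qquad
|N'(V)w|_0\le C\|w\|_{H^2}[V].
\]

\emph{Step 4: the tail.} Suppose that $\hat F(k+i\lambda)=0$. Since $F$
is real and even, $\hat F$ vanishes at all four zeros of $m$. If
$V\in H^2_{\rho_1}$ with $\rho\le\rho_1\le b_0$, then
$F\in H^0_{2\rho_1}$. So $\hat V=\hat F/m$ extends holomorphically, and
$V\in H^2_{\min(2\rho_1,b_0)}$ by the Paley--Wiener theorem. After
finitely many steps, $V\in H^2_{b_0}$. Plancherel's theorem on
$\im\xi=b_0$ and \eqref{mult} now give
\[
\|e^{b_0s}V\|_{H^2}\le C\|e^{b_0s}F\|_{L^2}\le Cr\|e^{b_0s}V\|_{H^2},
\]
with $C$ independent of $r$. For small $r$ this forces $V=0$, a
contradiction. This proves (c). \qed

\section{The reduction}

Fix a small $r$ and the family $V=V_d$ of Proposition~\ref{key}. Let $L$
be large and $\ell=L/3$. We write $O^*(Y)$ for a quantity bounded by
$e^{C\sqrt L}Y$. Consider parameters $d,\ell_1,\ell_2,\ell_3$ with
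\begin{equation}\label{par}
C^{-1}\le L|d-h|\le C,\qquad|\ell_n-\ell|\le4\sqrt L,\qquad
\ell_1+\ell_2+\ell_3=\Lambda:=Ld/h .
\end{equation}
The indices of $\ell_n$, $w_n$ and $\mu_n$ are taken modulo $3$. Define
$s_n$, $n\in\Z$, by $s_0=0$ and $s_{n+1}-s_n=\ell_n$. We look for a
$\Lambda$-periodic function
\[
v=\sum_{n\in\Z}u_n(\cdot-s_n),\qquad u_n=V+w_n .
\]

\begin{proposition}\label{red}
For large $L$ there are $w_n\in H^2_\rho$ and $\mu_n\in\R$, continuous in
the parameters, such that $\|w_n\|_{2,\rho}=O^*(e^{-\rho\ell/2})$ and
\begin{equation}\label{redeq}
\B(v)=\sum_{n\in\Z}\mu_nV'(\cdot-s_n).
\end{equation}
Moreover, with $\I(y)=\langle F(\cdot-y),V'\rangle$,
\begin{equation}\label{force}
\mu_n\langle V',u_n'\rangle=\I(\ell_{n-1})-\I(\ell_n)
+O^*(e^{-3\rho\ell/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi_n$ be the indicator function of the cell
$(-\ell_{n-1}/2,\ell_n/2)$, and let $\tilde u_n=v(\cdot+s_n)-u_n$. We
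solve
\[
m(D)u_n=\chi_nN(u_n+\tilde u_n)+\mu_nV',\qquad\langle w_n,V'\rangle=0 .
\]
Translating by $s_n$ and summing over $n$ gives \eqref{redeq}. The
equation can be written as
\begin{equation}\label{En}
\B(u_n)=E_n+\mu_nV',\qquad
E_n=\chi_n\bigl(N(u_n+\tilde u_n)-N(u_n)\bigr)-(1-\chi_n)N(u_n).
\end{equation}

Let $\|w_n\|_{2,\rho}\le e^{-\rho\ell/4}$ for all $n$. Then
$\|u_n\|_*+\|\tilde u_n\|_*\le Cr$, and
\begin{equation}\label{pt}
[u_n](j)\le Ce^{-\rho|j|},\qquad
[\tilde u_n](j)=O^*(e^{-\rho(\ell-|j|)}).
\end{equation}
By \eqref{mult}, the two parts of $E_n$ are bounded locally by
$C([u_n][\tilde u_n]+[\tilde u_n]^2)$ and $C[u_n]^2$. The first is
supported in $|j|\le\ell/2+C\sqrt L$, and the second in
$|j|\ge\ell/2-C\sqrt L$. Hence $\|E_n\|_{0,\rho}=O^*(e^{-\rho\ell/2})$.
By multilinearity, the Lipschitz constant of $E_n$ as a function of
$(w_1,w_2,w_3)$ obeys the same bound.

The remainder $\B(V+w_n)-\B'(V)w_n$ is quadratic from $H^2_\rho$ to
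$H^0_\rho$. The solution operator in Proposition~\ref{key}(e) has norm
$O(L^{n_0})$, by \eqref{par}. The contraction principle therefore solves
\eqref{En}, with the stated bound. For fixed $w_n$ the terms of the
equation are continuous in the parameters, and hence so is the fixed
point.

To prove \eqref{force}, pair \eqref{En} with $u_n'$. By \eqref{id},
$\mu_n\langle V',u_n'\rangle=-\langle E_n,u_n'\rangle$. The difference
$E_n-N'(u_n)\tilde u_n$ is bounded locally by $C[\tilde u_n]^2$ inside
the cell and by $C([u_n][\tilde u_n]+[u_n]^2)$ outside. By \eqref{pt},
its pairing with $u_n'$ is $O^*(e^{-3\rho\ell/2})$. Setting all $w_l$
equal to zero in $\langle N'(u_n)\tilde u_n,u_n'\rangle$ produces an
error $O^*(e^{-\rho\ell})\max_l\|w_l\|_{2,\rho}$, which is of the same
size.

Differentiating \eqref{id} at $V$ gives
$\langle N'(V)w,V'\rangle=\langle m(D)w,V'\rangle$ for all $w\in H^2$.
Since $m(D)V=F$, we conclude that
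\[
\langle E_n,u_n'\rangle=\sum_{l\ne n}\I(s_l-s_n)+O^*(e^{-3\rho\ell/2}).
\]
The function $\I$ is odd and $|\I(y)|\le Ce^{-\rho|y|}$. So only the
terms $l=n\pm1$ matter, and \eqref{force} follows.
\end{proof}

\section{Existence of solutions}

\begin{proof}[Proof of Theorem~\ref{th1}(i)]
By Plancherel's theorem,
\[
\I(y)=\frac1{2\pi}\int_\R\frac{i\xi\hat F(\xi)^2}{m(\xi)}e^{i\xi y}\,d\xi .
\]
For $y>0$ move the contour to $\im\xi=2\rho$. It crosses the simple poles
$\pm k+i\lambda$, whose residues are nonzero by
Proposition~\ref{key}(c). Thus
\begin{equation}\label{I}
\I(y)=I_0e^{-\lambda y}\cos(ky+\vartheta)+O(e^{-2\rho y}),
\end{equation}
where $I_0>0$ and $\vartheta$ are continuous in $d$.

For $(t_0,t_1,t_2)\in[\frac12,2]\times[0,\pi]^2$ put
\[
d=h-\frac{3\mathcal Mt_0}L,\qquad
\ell_n=\frac{2\pi q_n+t_n-\vartheta}k\quad(n=1,2),\qquad
\ell_3=\Lambda-\ell_1-\ell_2 .
\]
Since $k(d)=k(h)+O(1/L)$, the integers $q_n$ can be chosen, depending
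only on $L$, so that
\begin{equation}\label{gaps}
\ell_1=\ell-2\sqrt L+O(1),\quad\ell_2=\ell-\sqrt L+O(1),\quad
\ell_3=\ell+3\sqrt L+O(1).
\end{equation}
Then \eqref{par} holds, and we consider the three continuous functions
$d+\bar v-h$, $\mu_1$ and $\mu_3$.

First, $d+\bar v-h=3\mathcal ML^{-1}(1-t_0+o(1))$ has opposite signs on
the faces $t_0=\frac12$ and $t_0=2$. Next, $3\rho/2=\frac98\lambda(h)$.
So for $n=1,2$, both $\I(\ell_3)$ and the error in \eqref{force} are
$o(e^{-\lambda\ell_n})$. By \eqref{force} and \eqref{I},
\[
\mu_1\|V'\|_{L^2}^2=-I_0e^{-\lambda\ell_1}(\cos t_1+o(1)),\qquad
\mu_3\|V'\|_{L^2}^2=I_0e^{-\lambda\ell_2}(\cos t_2+o(1)).
\]
By the Poincar\'e--Miranda theorem, the three functions have a common
zero. At this zero, \eqref{id} and \eqref{redeq} give
$\mu_2\langle V'(\cdot-s_2),v'\rangle=0$. The inner product tends to
$\|V_h'\|_{L^2}^2$, so $\mu_2=0$.

Thus $\B(v)=0$. By \eqref{depth} we have a wave of depth $h$ and period
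$L$. By Lemma~\ref{loc}(c), it is smooth and lies within distance $Cr$ of
$\Psi_{c_0}$.

It remains to examine its symmetries. The surface is given by
$\eta(x(s))=d-h+v(s)$ with $x'(s)=1+Kv$. The integral of $|Kv|$ over a
period is bounded independently of $L$. So the points $x_n=x(s_n)$
satisfy $x_{n+1}-x_n=\ell_n+O(1)$. The set
\[
\{x:\ |\eta(x)+h-d|>\tfrac12\max|V_h|\}
\]
lies within a distance $R$ of these points and meets each interval
$[x_n-R,x_n+R]$, with $R$ independent of $L$. An isometry of $\R$ that
preserves $\eta$ preserves this set. It therefore induces a map
$n\mapsto n'\pm n$ that preserves the gaps up to $O(1)$. By \eqref{gaps},
the cyclic sequence $(\ell_1,\ell_2,\ell_3)$ admits no such map except
shifts by multiples of $3$. Hence $\eta$ has no axis of symmetry, and its
minimal period is $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $\gamma=0$ we have $\sigma_*=gh^2/3$, and $\Psi_{c_0}$ is a uniform
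flow with nonzero speed. If $\sigma>gh^2/3$, choose $\gamma>0$ with
$\sigma_*=\sigma$. Then $c_0=c_*$, and $\Psi_{c_0}'\ge c_*-\gamma h>0$ in
the fluid. In both cases nearby waves have no stagnation points.
\end{proof}

\begin{remark}\label{rem}
For $\gamma=0$, Theorem~\ref{th1}(i) also holds with the ordinary mean
depth, which is $d+L^{-1}\int_0^\Lambda v(1+Kv)$. One replaces
$\mathcal M$ by $\int V_h(1+KV_h)$, and treats $\Lambda\in[L-C,L+C]$ as a
fourth unknown, with the equation $\Lambda+d^{-1}\int_0^\Lambda v=L$. The
new mass is nonzero. For $\sigma=\sigma_*$ the added term is of lower
order. For $\sigma<\sigma_*$ its leading term is a nonzero multiple of
$B_0-2pm_0=2p+S$, in the notation of Appendix~A.
\end{remark}

\section{Symmetry of small waves}

The following argument is a direct form of the familiar reduction to a
planar reversible system; compare \cite{AK}.

\begin{proof}[Proof of Theorem~\ref{th1}(ii)]
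Let $m_*$ be the symbol $m$ for the parameters $(h,c_0)$. We claim that,
as a function of $\xi^2\ge0$, it has at most one zero, which is simple.
If $\sigma=0$ and $c_0\ne0$, its derivative is negative. If
$\sigma>\sigma_*$, it is convex. When $m_*(0)<0$ the claim follows at
once. When $m_*(0)\ge0$ we have $|c_0|\le c_*$, so the derivative at $0$
is $\sigma-hc_0^2/3>0$, and the claim follows again. Choose $b_0<b$ such
that $m_*$ has no nonreal zeros in $|\im\xi|\le b_0$.

Consider a periodic wave within distance $r$ of $\Psi_{c_0}$, and write
it in conformal variables with $d=h$. Choose $c$ to match the value of
$\psi$ on the bottom. Then $\B(v)$ is constant and $|c-c_0|\le Cr$. The
harmonic function $\im z^{-1}-y$ has boundary values $0$ and $-\eta$. So
Schauder estimates give $\|v\|_*\le Cr$, with $C$ independent of the
period.

Translate so that $v'(0)=0$, and put $w(s)=v(s)-v(-s)$. Then
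$w(0)=w'(0)=0$. By Lemma~\ref{loc},
\[
m_*(D)w=\phi,\qquad|\phi|_q\le Cr[w],
\]
where $q=0$ if $\sigma>0$ and $q=1$ if $\sigma=0$. Let
$\|w\|=\sup_je^{-b_0|j|/2}|w|_2(j)$, which is finite.

If $m_*$ has no real zero, Lemma~\ref{loc}(a) gives $\|w\|\le Cr\|w\|$.
Otherwise $m_*=(\xi^2-k_0^2)/\mathsf m$, where $k_0\ge0$ and $\mathsf m$
is holomorphic of order $q$ in the strip. Then
$-w''-k_0^2w=\mathsf m(D)\phi$. Duhamel's formula with zero initial data
and Lemma~\ref{loc}(a) again give $\|w\|\le Cr\|w\|$. For small $r$ we
conclude that $w=0$, so the surface is symmetric.
\end{proof}

\section{Waves with affine vorticity}

We prove Theorem~\ref{th2} by making the coupling coefficient of a $1:j$
resonance vanish. This is the mechanism of \cite{MS,Seth}.

\subsection{The resonance}

Let $k\in\frac{2\pi}L\mathbb N$ be large and $c>0$. Let $\Psi$ solve
$\Psi''=\gamma-a\Psi$ with $\Psi(h)=0$ and $\Psi'(h)=c$. Put
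\[
q=\frac{g+\sigma k^2}{c^2},\quad\tau=\frac{\sigma k^2}{g+\sigma k^2},
\quad\omega=\frac\gamma c,\quad\lambda_n=n^2k^2-a,\quad
K_n=\sqrt{\lambda_n}\coth\bigl(h\sqrt{\lambda_n}\bigr).
\]
Suppose that $K_n$ is finite for all $n\ge1$, and consider small
$\eta\in C^{2,1/2}$ of period $2\pi/k$.

The depth of $\Omega_\eta$ is the period divided by the Dirichlet
integral of the harmonic function with boundary values $0$ and $1$. It is
a smooth function of $\eta$, equal to $h+\bar\eta+O(\|\eta\|^2)$. We fix
it at $h$. This determines the mean $\bar\eta$ as a quadratically small
function of $\eta-\bar\eta$.

There is a unique $\psi$, smooth in $\eta$, which satisfies \eqref{ww}
apart from the Bernoulli condition and for which $\psi_y$ has mean $c$ on
the surface. Indeed, at $\eta=0$ this is a nonresonant Dirichlet problem
for each nonzero Fourier mode, and a Cauchy problem for the zero mode.
Let $\mathcal G(\eta)$ be the mean-zero part of
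$c^{-2}(\frac12|\nabla\psi|^2+g\eta+\sigma\varkappa)$ on the surface. It
takes values in $C^{0,1/2}$ if $\sigma>0$, and in $C^{1,1/2}$ if
$\sigma=0$. The argument for \eqref{id} gives
$\int\mathcal G(\eta)\eta'=0$. The linearization at $0$ is Fredholm of
index zero, and multiplies $e^{\pm inkx}$ by
\[
m_n=\omega+q+(n^2-1)\tau q-K_n .
\]
So $m_1=m_j=0$ means
\begin{equation}\label{res}
\omega=K_1-q,\qquad K_j-K_1=(j^2-1)\tau q .
\end{equation}

Let $a_*=\frac74$ if $\sigma>0$, and $a_*=\frac{63}{16}$ if $\sigma=0$.
Let $a$ range over an interval between consecutive poles of $K_1$ whose
closure contains $a_*k^2$. This interval has length $O(k)$. On it $K_1$
decreases from $+\infty$ to $-\infty$, with $\partial_aK_1\le-h/4$. For
$n=2,3$ we have $K_n/k\to\sqrt{n^2-a_*}$ and $\partial_aK_n=O(1/k)$.
Hence for each $q>0$ the system \eqref{res} has a unique solution
$(a,\omega)$. It is analytic in $q$, and the Jacobian of $(m_1,m_j)$ with
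respect to $(a,\omega)$ is nonzero.

No other mode resonates. If $\sigma=0$, then $m_n=K_3-K_n$, and $K_n$ is
strictly increasing for $n\ge2$. If $\sigma>0$, we restrict to
$k/3\le q\le k$. Then $\tau\to1$ and $m_n=(n^2-4)\tau q-(K_n-K_2)$. This
is positive for $n\ge3$, because by concavity
\[
\frac{K_n-K_2}{n^2-4}\le\frac{K_3-K_2}5<\frac k4 .
\]

Near any such parameter point, the Lyapunov--Schmidt procedure reduces
$\mathcal G=0$ to two equations $F_1=F_j=0$. Here $F_n$ and $z_n$ are the
coefficients of $e^{inkx}$ in $\mathcal G$ and $\eta$. The map
$(F_1,F_j)$ is smooth, and commutes with complex conjugation and with
$(z_1,z_j)\mapsto(e^{i\theta}z_1,e^{ij\theta}z_j)$. Every such map has
the form
\[
F_1=P_1z_1+R_1\bar z_1^{\,j-1}z_j,\qquad F_j=P_jz_j+R_jz_1^j,
\]
where $P_n,R_n$ are smooth real functions of $(z_1,z_j)$ and the
parameters \cite[Chapter~XX]{GSS}. At $z=0$ we have $P_n=m_n$.

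\subsection{The coupling coefficient}

We show that $R_j|_{z=0}$ changes sign along the curve \eqref{res}. Only
pure powers of $t=z_1e^{ikx}$ contribute to it. So we write
\[
\eta=t+\eta_2t^2,\qquad
\psi=\Psi-c\sum_{n\le3}\chi_nt^n\phi_n(y),
\]
where $\phi_n''=\lambda_n\phi_n$, $\phi_n(0)=0$, $\phi_n(h)=1$, and
$\eta_2=0$ if $j=2$. The condition $\psi=0$ on the surface gives
\[
\chi_1=1,\qquad\chi_2=\eta_2+\tfrac12\omega-K_1,\qquad
\chi_3=-q\eta_2-K_2\chi_2+\tfrac13a-\tfrac12k^2 .
\]
On the surface, $\psi_y/c=1-qt+U_2t^2+U_3t^3+\cdots$, where
\[
U_2=\omega\eta_2-\tfrac12a-K_2\chi_2-\lambda_1,\qquad
U_3=-k^2\eta_2-\tfrac16a\omega-K_3\chi_3-\lambda_2\chi_2
-\tfrac12\lambda_1K_1 .
\]
Also $|\nabla\psi|^2=\psi_y^2(1+\eta'^2)$ there. So the coefficient of
$t^2$ in $\mathcal G$ is $m_2\eta_2+\frac12\Gamma$, with
\[
\Gamma=q^2+(K_1+q)K_2+a-3k^2 .
\]

If $\sigma>0$, then $2R_2=\Gamma=q^2-3qk+k^2+o(k^2)$ by \eqref{res}. This
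is positive at $q=k/3$ and negative at $q=k$.

If $\sigma=0$, then $K_1=K_3$, and $a$ does not depend on $q$. The second
mode equation gives $\eta_2=-\Gamma/(2(K_1-K_2))$. The coefficient of
$t^3$ is
\begin{align*}
R_3&=U_3-qU_2-2k^2\eta_2+k^2q\\
&=(q^2+K_1q+K_1^2+a-7k^2)\eta_2+\tfrac12q^3+\tfrac12K_1q^2
+(\tfrac52k^2-\tfrac13a)q+\tfrac12K_1k^2 .
\end{align*}
We have $K_1/k\to\frac94$ and $K_2/k\to\frac14$. So $R_3$ is a quartic
polynomial in $q$ with negative leading coefficient. At $q=0$,
$\eta_2/k\to-\frac38$ and $R_3/k^3\to\frac38$. Hence $R_3$ changes sign
at some $q>0$.

\begin{proof}[Proof of Theorem~\ref{th2}]
Perform the reduction near a point where $R_j|_{z=0}$ changes sign. For
small $z$, solve $P_1=P_j=0$ for $(a,\omega)$ by the implicit function
theorem. Then solve $R_j=0$ for $q$ by the intermediate value theorem.
Now $F_j=0$, so $\mathcal G=2\re(F_1e^{ikx})$. The identity
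$\int\mathcal G\eta'=0$ becomes $R_1\im(\bar z_1^{\,j}z_j)=0$. Hence
$R_1=0$ and $\mathcal G=0$.

If $\eta(x_0+\cdot)$ were even, all its Fourier coefficients would be
real. Then the translation invariant number $\bar z_1^{\,j}z_j$ would be
real, contrary to the assumption.
\end{proof}

\appendix
\section{The coefficients of the envelope equation}

The positivity of $\nu$ corresponds to the focusing property established
in \cite[Appendix~B]{GW}. We give a short proof in our variables. At
$\delta=0$, \eqref{N0} gives
\[
\nu=\Theta^2\bigl(M_0(0)^{-1}+\tfrac12M_0(2)^{-1}\bigr)>0,
\]
and $\tN_2(\cos,\cos)$ has mean $\Theta/2>0$.

Let $\delta>0$ and $\ep=0$. Use units in which $d=c=1$, so that
$\sigma=\beta$, $\gamma=\omega$ and $g=G-\omega$. Write $k=\delta$,
$p=f(k)>1$ and $S=p^2-k^2=k^2/\sinh^2k<1$. Then $f(2k)=2p-S/p$, and
\begin{gather*}
G=\tfrac12(p+S),\qquad T:=\beta k^2=\tfrac12(p-S),\\
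m_0:=m(0)=G-1,\qquad m_2:=m(2k)=\tfrac12p-\tfrac32S+S/p .
\end{gather*}
Both $m_0$ and $m_2$ are positive, by \eqref{M}. Put $X=Kv$, $Y=v'$ and
$Z=vX-\frac12K(v^2)$. The linear part of $|z'|^2\B(v)$ is $m(D)v$, and
its quadratic and cubic parts are
\begin{gather*}
\omega Z+\tfrac12\omega^2v^2+2gvX-\tfrac12(X^2+Y^2)+\beta YX',\\
\omega^2vZ+gv(X^2+Y^2)+\beta(\tfrac12Y^2Y'-XYX').
\end{gather*}
Insert $v=t\cos ks+t^2(a_0+a_2\cos2ks)$. The term of order $t^2$ is
\[
m_0a_0+\tfrac14B_0+(m_2a_2+\tfrac14B_2)\cos2ks,
\]
and the coefficient of $t^3\cos ks$ is
$\frac18B_3+B_0a_0+(\frac12B_2+pm_2)a_2$, where
\begin{align*}
B_0&=g(1+2p)+\omega^2-T,\\
B_2&=g(4p-S/p)+\omega^2-T(2p+S/p),\\
B_3&=g(8p^2-2S)+\omega^2(4p-2+S/p)-T(3p^2-S).
\end{align*}

The mean of $\tN_2(\cos,\cos)$ is $B_0/4$. As a function of
$\omega\in[0,G]$, $B_0$ is decreasing. So
$B_0\ge G^2+G-p\ge2G-p=S>0$.

Choose $a_0,a_2$ to cancel the term of order $t^2$. Then the factor
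$|z'|^2$ does not affect the order $t^3$, and the coefficient of
$t^3\cos ks$ equals $-\delta^{-4}\nu$. Therefore
\begin{align*}
8\delta^{-4}\nu&=\frac{2B_0^2}{m_0}+\frac{(B_2+pm_2)^2}{m_2}-p^2m_2-B_3\\
&\ge4pB_0-2p^2m_0-p^2m_2-B_3\\
&=2(p-\omega)^2+S\bigl(\tfrac72p-p^2+\tfrac32S-2\omega-\omega^2/p\bigr).
\end{align*}
The last expression decreases in $\omega\in[0,G]$. At $\omega=G$ it
equals
\[
p\bigl(\tfrac12p+\tfrac54S-pS\bigr)+\tfrac12S^2-\frac{S^3}{4p}.
\]
The last two terms have a positive sum. The bracket is affine in $S$,
with the values $p/2$ at $S=0$ and $\frac54-\frac p2$ at $S=1$. So it is
positive if $p\le\frac52$. If $p>\frac52$, then $k>2$ and $S<\frac12$,
and the bracket is again positive. Hence $\nu>0$.

\end{document}
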